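\documentclass[hidelinks]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\by}{\mathbf{y}}
\newcommand{\rind}{r_{\mathrm{ind}}}

\title{Induced Ramsey numbers of sparse graphs versus arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Alon, Krivelevich, and Sudakov conjectured, and Dragani\'c and Sudakov recently proved, that the Ramsey number of a graph of maximum degree $\Delta$ versus a clique is polynomial with exponent $O(\Delta)$. We prove the induced version, with an arbitrary graph in place of the clique: if $F$ and $H$ have at most $n$ vertices and $F$ has maximum degree $\Delta$, then $\rind(F,H)\le n^{O(\Delta)}$. The exponent is best possible up to a constant factor. We also obtain the bound $n^{O(\sqrt m)}$ when $F$ has $m$ edges, and $n^{O(d^2)}$ when $F$ is $d$-degenerate.
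\end{abstract}

\section{Introduction}

For graphs $F$ and $H$, the \emph{Ramsey number} $r(F,H)$ is the least $N$ such that each red/blue colouring of $E(K_N)$ has a blue $F$ or a red $H$. If $F$ has $s$ vertices, then the theorem of Erd\H{o}s and Szekeres~\cite{ES} gives $r(F,K_t)\le t^{s-1}$. For sparse $F$ the exponent is much smaller. Alon, Krivelevich, and Sudakov~\cite{AKS} showed that it is $O(\Delta^2)$ for every fixed $F$ of maximum degree $\Delta$, and conjectured that it is $O(\Delta)$. Dragani\'c and Sudakov~\cite{DS} recently confirmed this by proving $r(F,K_t)\le 2s\,t^{8\Delta-2}$. In particular,
\begin{equation}\label{eq:ordinary}
    r(F,H)\le n^{O(\Delta)}
\end{equation}
whenever $F$ and $H$ have at most $n$ vertices and $F$ has maximum degree $\Delta$. In the other direction, random colourings give
\begin{equation}\label{eq:lower}
    r(K_{\Delta+1},K_n)\ge n^{\Omega(\Delta)}\qquad\text{for }1\le\Delta\le\sqrt n
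\end{equation}
(see \cite{Spencer}, and \cite{Bradac} for the exact exponent when $\Delta$ is fixed).

The \emph{induced Ramsey number} $\rind(F,H)$ is the least order of a graph $G$ such that each red/blue colouring of $E(G)$ has an induced copy of $F$ whose edges are blue or an induced copy of $H$ whose edges are red. Its existence is a theorem of Deuber~\cite{Deuber}, Erd\H{o}s, Hajnal, and P\'osa~\cite{EHP}, and R\"odl~\cite{Rodl}. Here one can no longer replace $H$ by a clique. In fact, a host of polynomial order contains only a vanishing proportion of all $n$-vertex graphs as induced subgraphs, so it has to be built for the particular graph $H$.

Let $F$ and $H$ have $s$ and $t$ vertices, where $s\le t$. Kohayakawa, Pr\"omel, and R\"odl~\cite{KPR} proved $\rind(F,H)\le t^{O(s\log t)}$ and conjectured that the exponent can be bounded in terms of $F$ alone. Zhong, Kashima, and Mao~\cite{ZKM} and Andrades, Campos, Filipe, and Kats~\cite{ACFK} established this with exponent $O(s^2)$. Nenadov~\cite{Nenadov} then proved
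\begin{equation}\label{eq:nenadov}
    \rind(F,H)\le (2t/s)^{O(s)},
\end{equation}
which also contains the diagonal bound $2^{O(t)}$ of Arag\~ao, Campos, Dahia, Filipe, and Marciano~\cite{ACDFM}. These results do not take the sparsity of $F$ into account, and for $s=t$ they are at best exponential.

Polynomial bounds are available when \emph{both} graphs are sparse. {\L}uczak and R\"odl~\cite{LR} proved Trotter's conjecture that graphs of bounded degree have polynomial induced Ramsey numbers. Fox and Sudakov~\cite{FS08} extended this to graphs of bounded degeneracy, and Conlon, Fox, and Zhao~\cite{CFZ} obtained the exponent $2\Delta+8$ for maximum degree $\Delta$. For arbitrary $H$, a bound polynomial in both $s$ and $t$ is known when $F$ is a tree~\cite{KPR}. This leaves the following problem: is $\rind(F,H)$ polynomial whenever $F$ has bounded degree? To our knowledge this was open already for cubic $F$. Even for fixed $F$ and $t\to\infty$, it was not known whether the exponent can be bounded in terms of the maximum degree.

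We solve this problem by showing that \eqref{eq:ordinary} holds for induced Ramsey numbers.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If $n\ge2$, the graphs $F$ and $H$ have at most $n$ vertices, and $F$ has maximum degree at most $\Delta\ge1$, then
$$
    \rind(F,H)\le n^{C\Delta}.
$$
\end{theorem}

Since $\rind(F,H)\ge r(F,H)$, the bound \eqref{eq:lower} shows that the exponent is optimal, up to the value of $C$, for all $\Delta\le\sqrt n$. For fixed $F$, the theorem replaces $s$ by $\Delta$ in the exponent of \eqref{eq:nenadov}. For bounded $\Delta$ and $s=t$, it turns an exponential bound into a polynomial one. The same proof applies to other notions of sparsity.

\begin{theorem}\label{thm:sparse}
There is an absolute constant $C$ such that the following holds for all $n\ge2$ and all graphs $F$ and $H$ with at most $n$ vertices.
\begin{enumerate}[(i)]
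    \item\label{it:edges} If $F$ has at most $m\ge1$ edges, then $\rind(F,H)\le n^{C\sqrt m}$.
    \item\label{it:degenerate} If $F$ is $d$-degenerate, where $d\ge1$, and has chromatic number at most $\chi$, then $\rind(F,H)\le n^{Cd\chi}$. In particular, $\rind(F,H)\le n^{2Cd^2}$.
\end{enumerate}
\end{theorem}

Part \eqref{it:edges} is an induced version of \cite[Theorem~1.9]{DS}, which settled a conjecture of Sudakov. Its exponent is optimal for $m\le n$, again by \eqref{eq:lower}. Part \eqref{it:degenerate} shows, for example, that the induced Ramsey number of a planar graph versus an arbitrary graph is polynomial. We do not know whether the factor $\chi$ in its exponent is needed.

Because $H$ is unrestricted, these theorems can be iterated, with the host from one step serving as $H$ in the next. Thus, if $F_1,\ldots,F_r$ have maximum degree at most $\Delta$, and they and $H$ have at most $n$ vertices, then the $(r+1)$-colour induced Ramsey number of $(F_1,\ldots,F_r,H)$ is at most $n^{(C\Delta)^r}$.

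\paragraph{Proof overview.} We describe the proof of Theorem~\ref{thm:main}. Take $M=6\Delta$. A pair of vertices is an edge of our host $G$ if it passes three tests:
\begin{itemize}
    \item it projects to an edge of a fixed graph $G_0$, which is induced Ramsey for $K_M$ versus a blow-up of $H$;
    \item it is orthogonal with respect to a symplectic form on a space of dimension $O(\Delta)$ over a field of polynomial size;
    \item it survives a random deletion of pairs, performed with probability of order $n^{-3}$.
\end{itemize}
The first test supplies the copies of $H$. The second makes $G$ sparse while keeping very large cliques, namely the totally isotropic subspaces. Placing $G_0$ on a random such subspace shows that a colouring with no red induced $H$ has many blue copies of $K_M$ (Lemma~\ref{lem:cliques}). Many blue cliques allow one to embed $F$ in blue, one vertex at a time, so that each vertex is chosen from a candidate set of density $n^{-O(\Delta)}$.

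The difficulty is to make this copy induced. The candidate set of a vertex is determined by the colouring and by the images of its neighbours, and these images may carry enough information to identify an earlier vertex $x$. The whole candidate set could then be orthogonal to $x$. However, if the earlier vertices are in general position, then most candidates are orthogonal to only $O(\Delta)$ of them. We use the deleted pairs to resolve these few conflicts, at a cost of $n^{O(1)}$ each.

For this to work, the pairs deleted at $x$ must be spread evenly over the candidate sets, although the colouring is chosen after the deletion. A union bound over all colourings is far too expensive. We therefore confine each vertex of $F$ to a small random \emph{pool}, chosen after the colouring. The relevant sets are then described by the colours at the few vertices in the pools, and a union bound over these descriptions is affordable (Lemma~\ref{lem:pools}).

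\paragraph{Comparison with previous work.} We use Nenadov's bound \eqref{eq:nenadov} as a black box, in the case where $F$ is a clique. The embedding in rounds along a blue clique, together with the count of bad lists in Section~\ref{sec:proof}, is due to Dragani\'c and Sudakov~\cite{DS}. For degenerate graphs we use dependent random choice with the clique-density ratio argument of Chen and Lin~\cite{CL}. We include both arguments in the form we need. Fox and Sudakov~\cite{FS09} combined dependent random choice with a sparse pseudorandom host to obtain induced copies, and orthogonality graphs over finite fields have often been used in Ramsey theory (see, e.g., \cite{CF}). The principle that the colouring of a small part of a random host has too little entropy to be correlated with the rest is used in \cite{ACDFM,Nenadov}. What is new here is the division of the nonedges between the symplectic form and the random deletion, and the use of pools to control the latter for all colourings at once.

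\section{A host with many blue cliques}\label{sec:host}

In this section we define the host and show that its colourings without a red induced $H$ are rich in blue cliques. We need the following case of \cite[Theorem~1.1]{Nenadov}.

\begin{theorem}[Nenadov]\label{thm:nenadov}
There is an absolute constant $C$ such that $\rind(K_s,H')\le(2t/s)^{Cs}$ for every graph $H'$ on $t$ vertices and every $1\le s\le t$.
\end{theorem}

Throughout Sections~\ref{sec:host} and~\ref{sec:pools}, $n$ is larger than a suitable absolute constant, $H$ is a graph on the vertex set $[n]$, and $M$ is an integer with $2\le M\le n^3$. For a graph $B$ and a set or list $S$ of its vertices, $N_B(S)$ denotes the common neighbourhood of $S$, with $N_B(\varnothing)=V(B)$.

Let $H'$ be obtained from $H$ by replacing each vertex with an independent set of size $n^8$ and each edge with a complete bipartite graph. By Theorem~\ref{thm:nenadov}, there are an absolute integer constant $C_0$ and a graph $G_0$ on $v_0\le n^{C_0M}$ vertices, every red/blue colouring of which has a blue $K_M$ or a red induced $H'$. Set
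$$
    k=(4C_0+13)M,\qquad D=2k,\qquad p=n^{-3},
$$
and fix a prime $q$ with $n^{22}\le q\le 2n^{22}$. We equip $\Fq^D\times\Fq^D$ with the nondegenerate alternating form
$$
    \omega\bigl((a,b),(a',b')\bigr)=a\cdot b'-b\cdot a'.
$$
The vertex set of the host is $V=V(G_0)\times(\Fq^D\times\Fq^D)$. We denote the two coordinates of $x\in V$ by $g(x)$ and $\xi(x)$, and write $x\perp y$ if $\omega(\xi(x),\xi(y))=0$. The order $N=|V|=v_0q^{4k}$ satisfies
\begin{equation}\label{eq:N}
    n^{88k}\le N\le n^{93k}\qquad\text{and}\qquad \ln N\le n^4.
\end{equation}

\begin{definition}[The host]
Given a family $W=(W_x)_{x\in V}$ of subsets of $V$, let $G=G(W)$ be the graph on $V$ in which $x$ and $y$ are adjacent if and only if
$$
    g(x)g(y)\in E(G_0),\qquad x\perp y,\qquad y\notin W_x,\qquad\text{and}\qquad x\notin W_y.
$$
We call $W$ \emph{thin} if, for all $U,U'\subseteq V$ of size $n^8$, at most $2pn^{16}$ pairs $(x,y)\in U\times U'$ have $y\in W_x$.
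\end{definition}

By a \emph{random} $W$ we mean one in which the events $y\in W_x$, for $(x,y)\in V^2$, are independent and have probability $p$. By Chernoff's inequality and \eqref{eq:N}, a random $W$ fails to be thin with probability at most
\begin{equation}\label{eq:thin}
    N^{2n^8}e^{-pn^{16}/3}\le\exp\bigl(2n^{12}-n^{13}/3\bigr)<1/2.
\end{equation}

\begin{lemma}\label{lem:cliques}
Suppose that $W$ is thin. Then every red/blue colouring of $G(W)$ with no red induced copy of $H$ has at least $n^{-kM}N^M$ ordered blue cliques of order $M$.
\end{lemma}
\begin{proof}
Choose a symmetric $D\times D$ matrix $\Lambda$ over $\Fq$, and vectors $a_g\in\Fq^D$ for $g\in V(G_0)$, all uniformly and independently at random. Put
$$
    x_g=\bigl(g,(a_g,\Lambda a_g)\bigr)\in V.
$$
These vertices are distinct, and they are pairwise orthogonal because $\Lambda$ is symmetric. Colour an edge $gg'$ of $G_0$ blue if $x_gx_{g'}$ is a blue edge of $G$, and red otherwise.

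We first show that this colouring of $G_0$ never has a red induced $H'$. Suppose it does, and let $U_1,\ldots,U_n\subseteq V$ be the images of the parts of this copy under $g\mapsto x_g$. Choose $y_i\in U_i$ uniformly and independently. As $W$ is thin, the probability that $y_j\in W_{y_i}$ for some $i\ne j$ is at most $2pn^2<1$. Fix a choice for which this does not happen. If $ij\in E(H)$, then $y_iy_j$ is an edge of $G$ which is not blue, and so is red. If $ij\notin E(H)$, then $g(y_i)g(y_j)\notin E(G_0)$, so $y_iy_j$ is not an edge of $G$. Hence $y_1,\ldots,y_n$ form a red induced copy of $H$, a contradiction.

It follows that $G_0$ always has a blue $K_M$. Therefore, there are distinct $g_1,\ldots,g_M\in V(G_0)$ such that $(x_{g_1},\ldots,x_{g_M})$ is a blue clique of $G$ with probability at least $v_0^{-M}$. To convert this into a count, we discard the outcomes in which $a_{g_1},\ldots,a_{g_M}$ have low rank. Let $j$ be the least positive integer with
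$$
    2^Mq^{-(D-M)j}\le\tfrac12v_0^{-M}.
$$
If the rank is at most $M-j$, then at least $j$ of the vectors lie in the span of their predecessors. This has probability at most $2^Mq^{-(D-M)j}$. Thus, with probability at least $\frac12v_0^{-M}$, we obtain a blue clique and the rank exceeds $M-j$.

Next, fix $a_1,\ldots,a_M\in\Fq^D$ of rank $\rho>M-j$, and $b_1,\ldots,b_M\in\Fq^D$. The distribution of $\Lambda$ is invariant under $\Lambda\mapsto T^{\mathsf T}\Lambda T$ for invertible $T$. After such a change of basis, the equations $\Lambda a_i=b_i$ prescribe the first $\rho$ columns of the matrix, which contain $D\rho-\binom\rho2$ independent entries. Consequently,
$$
    \Pr\bigl[\xi(x_{g_i})=(a_i,b_i)\text{ for all }i\bigr]\le q^{-DM}q^{-D\rho+\binom\rho2}\le q^{-2DM+D(j-1)+M^2/2}.
$$
The minimality of $j$ gives $q^{(D-M)(j-1)}\le2^{M+1}v_0^M$. Since $D\ge2M$, this implies $q^{D(j-1)}\le4^{M+1}v_0^{2M}$. Using $q^{2D}=N/v_0$, we conclude that the number of ordered blue cliques of order $M$ is at least
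$$
    \tfrac12v_0^{-M}q^{2DM-D(j-1)-M^2/2}\ge2^{-2M-3}v_0^{-4M}q^{-M^2/2}N^M\ge n^{-(4C_0+13)M^2}N^M=n^{-kM}N^M. \qedhere
$$
\end{proof}

\section{Induced extensions via random pools}\label{sec:pools}

We now show that any sufficiently large blue common neighbourhood can be used to extend an induced embedding by one vertex. Set
$$
    \beta=n^{-20k}\qquad\text{and}\qquad\sigma=n^{26k}.
$$
A \emph{pool} is a list of $\sigma$ elements of $V$, and it is \emph{random} if its entries are uniform and independent. Given pools $P_1,\ldots,P_n$, a \emph{partial transversal} is a family $(x_u)_{u\in I}$ with $I\subseteq[n]$ and $x_u\in P_u$ for each $u\in I$. It is \emph{generic} if, for every $K\subseteq I$ with $|K|\le k$, the vectors $\xi(x_u)$ with $u\in K$ are linearly independent. Note that the vertices of a generic partial transversal are distinct.

\begin{definition}[Flexible pools]
Let $B$ be a graph on $V$, and let $Z\subseteq V$. The pools $P_1,\ldots,P_n$ are \emph{$(B,Z)$-flexible} if the following holds for every generic partial transversal $(x_u)_{u\in I}$, every $v\in[n]\setminus I$, and all $J\subseteq I$ and $Z'\subseteq Z$. If the set
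$$
    U=N_B\bigl(Z'\cup\{x_u:u\in J\}\bigr)
$$
has at least $\beta N$ elements, then there is $x_v\in U\cap P_v$ such that $(x_u)_{u\in I\cup\{v\}}$ is generic and $x_ux_v\notin E(G)$ for all $u\in I\setminus J$.
\end{definition}

The main work is in the next lemma. The order of the quantifiers matters: the graph $B$ may depend on $W$ in an arbitrary way.

\begin{lemma}\label{lem:pools}
There is a thin family $W$ such that the host $G=G(W)$ has the following property. For every graph $B$ on $V$ and every $Z\subseteq V$ with $|Z|\le n^3$, independent random pools $P_1,\ldots,P_n$ are $(B,Z)$-flexible with probability at least $1/2$.
\end{lemma}

We begin by describing the sets that arise in the proof. For $I\subseteq[n]$, $\mathbf x=(x_u)_{u\in I}\in V^I$, and $X\subseteq I$, let $A(\mathbf x,X)$ be the set of all $y\in V$ such that
\begin{itemize}
    \item $\xi(y)$ does not lie in the span of any $k-1$ or fewer of the vectors $\xi(x_u)$, and
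    \item $\{u\in I:x_u\perp y\}=X$.
\end{itemize}
Let $\cA$ be the family of all these sets. It does not depend on $W$, and $|\cA|\le(2N+1)^n$. Put
$$
    \gamma=n^{-25k}\qquad\text{and}\qquad h=n^{27k}.
$$
For a collection $\cS$ of at most $h$ subsets of $V$, let $\cF(\cS)$ consist of those sets of the form
$$
    A\cap S_1\cap\cdots\cap S_r,\qquad A\in\cA,\quad S_1,\ldots,S_r\in\cS,\quad 0\le r\le2n^3,
$$
which have at least $\gamma N$ elements. By \eqref{eq:N},
\begin{equation}\label{eq:family}
    |\cF(\cS)|\le(2N+1)^n(h+1)^{2n^3}\le e^{n^8}.
\end{equation}
We call $x\in V$ \emph{exceptional for $\cS$} if $|U\cap W_x|<p|U|/2$ for some $U\in\cF(\cS)$.

A given vertex $x$ can be exceptional, for instance when $V\setminus W_x\in\cS$. But $\cS$ is specified by $hN$ bits, whereas making a vertex exceptional costs about $p\gamma N$ bits. This limits the number of exceptional vertices, for all $\cS$ simultaneously.

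\begin{lemma}\label{lem:exceptional}
With probability at least $1/2$, a random $W$ has the following property: for every collection $\cS$ of at most $h$ subsets of $V$, fewer than $n^{53k}$ vertices are exceptional for $\cS$.
\end{lemma}
\begin{proof}
Fix $\cS$. By \eqref{eq:N} we have $p\gamma N\ge n^{62k}$. Chernoff's inequality and \eqref{eq:family} therefore show that a fixed $x\in V$ is exceptional with probability at most
$$
    e^{n^8}e^{-p\gamma N/8}\le e^{-p\gamma N/16}.
$$
This event is determined by $W_x$, so the events for different vertices are independent. Write $L=n^{53k}$. The probability that at least $L$ vertices are exceptional for $\cS$ is at most
$$
    N^Le^{-Lp\gamma N/16}\le e^{-Lp\gamma N/32}\le e^{-hN},
$$
where the last inequality holds because $Lp\gamma=n^{28k-3}\ge32h$. Adding copies of $V$ to $\cS$ does not change $\cF(\cS)$, so it suffices to consider the $2^{hN}$ lists of exactly $h$ sets. A union bound shows that the property fails with probability at most $(2/e)^{hN}<1/2$.
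\end{proof}

The bound $n^{53k}$ is so much smaller than $N$ that a random pool avoids all the vertices which are exceptional for the sets defined by the \emph{other} pools. This is the independence that we need.

\begin{proof}[Proof of Lemma~\ref{lem:pools}]
By \eqref{eq:thin}, we may fix a thin family $W$ with the property in Lemma~\ref{lem:exceptional}. Let $B$ and $Z$ be given. For $v\in[n]$, let $\cS_v$ consist of the sets $N_B(w)$ and $W_w$ for all $w\in Z\cup\bigcup_{u\ne v}P_u$. Then $|\cS_v|\le2(n^3+n\sigma)\le h$, and $\cS_v$ is independent of $P_v$. Consider the following two conditions:
\begin{enumerate}[(a)]
    \item\label{it:a} for every $v\in[n]$, no vertex of $P_v$ is exceptional for $\cS_v$;
    \item\label{it:b} for every $v\in[n]$, the pool $P_v$ meets every member of $\cF(\cS_v)$.
\end{enumerate}
For each $v$, we expose $P_v$ after the other pools. By \eqref{eq:N} and \eqref{eq:family}, the probability that one of the conditions fails is at most
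$$
    \frac{n\sigma n^{53k}}{N}+ne^{n^8}(1-\gamma)^\sigma\le n^{1-9k}+ne^{n^8-n^k}<1/2.
$$
It remains to show that \eqref{it:a} and \eqref{it:b} imply flexibility. Let $\mathbf x=(x_u)_{u\in I}$, $v$, $J$, $Z'$, and $U$ be as in the definition, with $|U|\ge\beta N$.

\paragraph{Using the form.} The set $I$ has at most $n^k$ subsets of size less than $k$, and at most $n^k$ subsets of size $k$. Hence the proportion of $y\in V$ for which $\xi(y)$ lies in the span of at most $k-1$ of the vectors $\xi(x_u)$ is at most $n^kq^{-3k}\le\beta/4$. Since $\mathbf x$ is generic and $\omega$ is nondegenerate, any $k$ of the conditions $x_u\perp y$ are independent linear equations in $\xi(y)$. The proportion of $y\in V$ that are orthogonal to at least $k$ of the $x_u$ is thus at most $n^kq^{-k}\le\beta/4$. At least $\beta N/2$ vertices of $U$ are of neither kind. By the pigeonhole principle, there is $X\subseteq I$ with $|X|<k$ such that
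$$
    U_0:=U\cap A(\mathbf x,X)\qquad\text{satisfies}\qquad|U_0|\ge\frac{\beta N}{2n^k}.
$$

\paragraph{Using the deleted pairs.} Write $X\setminus J=\{u_1,\ldots,u_\ell\}$, so that $\ell<k$, and define
$$
    U_i=U_{i-1}\cap W_{x_{u_i}}\qquad\text{for }1\le i\le\ell.
$$
We show by induction that $|U_i|\ge(p/2)^i|U_0|$. Observe first that this bound implies
$$
    |U_i|\ge\Bigl(\frac p2\Bigr)^k\frac{\beta N}{2n^k}=2^{-k-1}n^{-24k}N\ge\gamma N.
$$
Suppose that it holds for $i-1$. The set $U_{i-1}$ is the intersection of $A(\mathbf x,X)\in\cA$ with the following sets, of which there are at most $n^3+n$:
$$
    N_B(z)\quad(z\in Z'),\qquad N_B(x_u)\quad(u\in J),\qquad W_{x_{u_{i'}}}\quad(i'<i).
$$
As $u_i\notin J\cup\{u_1,\ldots,u_{i-1}\}$, all of them belong to $\cS_{u_i}$. Therefore $U_{i-1}\in\cF(\cS_{u_i})$. Since $x_{u_i}\in P_{u_i}$, condition \eqref{it:a} gives $|U_i|\ge p|U_{i-1}|/2$, which completes the induction.

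In the same way, $v\notin I$ implies $U_\ell\in\cF(\cS_v)$. By \eqref{it:b}, we can choose $x_v\in U_\ell\cap P_v$. This vertex lies in $U$, and the extended transversal is generic because $x_v\in A(\mathbf x,X)$. Finally, let $u\in I\setminus J$. If $u\notin X$, then $x_u\not\perp x_v$. If $u\in X$, then $x_v\in W_{x_u}$. In both cases $x_ux_v\notin E(G)$, as required.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:sparse}}\label{sec:proof}

Increasing $n$ to an absolute constant affects only the value of $C$, so we may assume that $n$ is large. By adding isolated vertices, we may also assume that $V(F)=V(H)=[n]$. For a suitable $M$, let $G$ be the host given by Lemma~\ref{lem:pools}. It has $N\le n^{93k}=n^{O(M)}$ vertices. Fix a colouring of $G$ with no red induced $H$, and let $B$ be the graph on $V$ formed by the blue edges. Our task is to find a blue induced $F$.

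In both of the lemmas below, we choose a blue clique $Z$ and $(B,Z)$-flexible pools, and then build a generic partial transversal $(x_u)_{u\in I}$ one vertex at a time. The \emph{list} $\by_v$ of a vertex $v\notin I$ records the images of its neighbours in $I$, in the order in which they were embedded. Whenever $Z'\subseteq Z$ and $|N_B(Z'\cup\by_v)|\ge\beta N$, flexibility, with $J$ the set of neighbours of $v$ in $I$, provides an image $x_v\in N_B(Z'\cup\by_v)$. We refer to this step as \emph{embedding $v$ with respect to $Z'$}. The new vertex is joined in blue to the images of the neighbours of $v$, and is nonadjacent in $G$ to all other images. Hence, if all vertices get embedded, we have a blue induced copy of $F$.

A \emph{pool sequence} is a sequence of entries taken from distinct pools. Every list $\by_v$ is a pool sequence. There are at most $(n\sigma)^r\le n^{27kr}$ choices for the positions of the entries in a pool sequence of length $r$. If the pools are random, then each such choice gives a uniformly random element of $V^r$.

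The first lemma follows the embedding scheme of Dragani\'c and Sudakov~\cite[Section~2]{DS}.

\begin{lemma}\label{lem:rounds}
Let $1\le\Delta\le n$ and $M=6\Delta$. Suppose that $V(F)=L_1\cup L_2$ is a partition such that $F[L_1]$ has maximum degree at most $\Delta$ and every vertex of $L_2$ has degree at most $\Delta$ in $F$. Then $G$ has a blue induced copy of $F$.
\end{lemma}
\begin{proof}
For $z=(z_1,\ldots,z_M)\in V^M$, an index $i\in[M]$, and a sequence $\by$ of vertices, write
$$
    U_i(\by)=N_B\bigl(\{z_{i+1},\ldots,z_M\}\cup\by\bigr).
$$
Say that $\by$ \emph{blocks} $i$ if some initial segment $\by'$ of $\by$, possibly empty, satisfies $z_i\in U_i(\by')$ and $|U_i(\by')|<\beta N$. Call $\by$ \emph{bad} if it blocks at least $2\Delta$ indices.

Fix $\by$. The sets $U_i(\by')$ corresponding to its initial segments are nested, and they depend on $z$ only through $z_{i+1},\ldots,z_M$. Once these vertices are known, there are therefore fewer than $\beta N$ values of $z_i$ for which $\by$ blocks $i$. Choosing the blocked indices and then the vertices $z_M,\ldots,z_1$ in this order, we see that $\by$ is bad for at most $2^M\beta^{2\Delta}N^M$ tuples $z$.

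Now let $z$ be a uniformly random ordered blue clique of order $M$, and let $Z$ be its vertex set. By Lemma~\ref{lem:cliques}, a fixed $\by$ is bad with probability at most
$$
    2^M\beta^{2\Delta}n^{kM}=2^{6\Delta}n^{-34k\Delta}.
$$
Choose random pools, independently of each other and of $z$. The expected number of bad pool sequences of length at most $\Delta$ is at most
$$
    (\Delta+1)\,n^{27k\Delta}\cdot2^{6\Delta}n^{-34k\Delta}<1/2.
$$
By Lemma~\ref{lem:pools}, we can thus fix $z$ and $(B,Z)$-flexible pools for which no pool sequence of length at most $\Delta$ is bad.

We embed $F$ in $M$ rounds. Rounds $1,\ldots,3\Delta$ are assigned to $L_1$, and rounds $3\Delta+1,\ldots,6\Delta$ to $L_2$. In round $i$, we go once through the unembedded vertices of the corresponding part. If such a vertex $v$ has $|U_i(\by_v)|\ge\beta N$ when it is examined, we embed it with respect to $\{z_{i+1},\ldots,z_M\}$.

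Suppose that $v\in L_j$ is still unembedded after the last round assigned to $L_j$, and let $\by$ be its list at that moment. By the assumption on $F$, this list has length at most $\Delta$. So in at least $2\Delta$ of the rounds assigned to $L_j$, no neighbour of $v$ was embedded. Let $i$ be such a round, and let $\by'$ be the list of $v$ during it. As $v$ was not embedded, $|U_i(\by')|<\beta N$. Every entry of $\by'$ was embedded before round $i$, and so is joined in blue to $z_i$. The same is true of $z_{i+1},\ldots,z_M$, whence $z_i\in U_i(\by')$. Thus $\by$ blocks $i$, and $\by$ is a bad pool sequence. This contradiction shows that all vertices are embedded.
\end{proof}

For degenerate graphs, the order of the embedding is prescribed in advance, and we reserve a separate part of the clique for each colour class of $F$. The choice of the order of the clique follows Chen and Lin~\cite{CL}.

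\begin{lemma}\label{lem:degenerate}
Let $1\le d,\chi\le n$ and $M=4d\chi$. If $F$ is $d$-degenerate and $\chi$-colourable, then $G$ has a blue induced copy of $F$.
\end{lemma}
\begin{proof}
Put $T=2d$, so that $M=2\chi T$, and let $\kappa_jN^j$ be the number of ordered blue cliques of order $j$. By Lemma~\ref{lem:cliques},
$$
    \prod_{i=\chi+1}^{2\chi}\frac{\kappa_{(i-1)T}}{\kappa_{iT}}=\frac{\kappa_{\chi T}}{\kappa_M}\le n^{kM}.
$$
Hence there is $j$ with $\chi T<j\le M$ and $\kappa_{j-T}\le n^{4kd}\kappa_j$. Choose an ordered blue clique of order $j$ uniformly at random, and let $Z$ be its vertex set. Divide its first $\chi T$ vertices into consecutive groups $Z_1,\ldots,Z_\chi$ of size $T$. For $c\in[\chi]$ and a sequence $\by$ of vertices, write
$$
    U_c(\by)=N_B\bigl((Z\setminus Z_c)\cup\by\bigr).
$$
Call $\by$ \emph{bad} if $Z_c\subseteq U_c(\by)$ and $|U_c(\by)|<\beta N$ for some $c\in[\chi]$.

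Fix $\by$ and $c$. There are $\kappa_{j-T}N^{j-T}$ possibilities for the ordered clique on $Z\setminus Z_c$, and each of them determines $U_c(\by)$. If this set has fewer than $\beta N$ elements, then there are at most $(\beta N)^T$ ways of choosing $Z_c$ inside it. So $\by$ is bad with probability at most
$$
    \chi\beta^T\kappa_{j-T}/\kappa_j\le\chi n^{-36kd}.
$$
For independent random pools, the expected number of bad pool sequences of length at most $d$ is at most $(d+1)n^{27kd}\cdot\chi n^{-36kd}<1/2$. By Lemma~\ref{lem:pools}, we can fix the clique and $(B,Z)$-flexible pools so that there is no such sequence.

Let $c:V(F)\to[\chi]$ be a proper colouring, and order $V(F)$ so that each vertex has at most $d$ earlier neighbours. In this order, we embed each vertex $v$ with respect to $Z\setminus Z_{c(v)}$. To see that this is possible, note that each earlier neighbour $u$ of $v$ has $c(u)\ne c(v)$, so its image is joined in blue to all of $Z_{c(v)}$. Since $Z$ is a blue clique, it follows that $Z_{c(v)}\subseteq U_{c(v)}(\by_v)$. As $\by_v$ is not bad, $|U_{c(v)}(\by_v)|\ge\beta N$, and $v$ can be embedded.
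\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:sparse}]
We may assume that $\Delta,d,\chi\le n$ and $m\le\binom n2$. Each value of $M$ used below then satisfies $2\le M\le n^3$. Recall that the host has $n^{O(M)}$ vertices.

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:rounds} with $L_1=\varnothing$ and $M=6\Delta$.

For Theorem~\ref{thm:sparse}\eqref{it:edges}, let $\Delta=\lceil\sqrt{2m}\,\rceil$, let $L_1$ be the set of vertices of degree greater than $\Delta$, and let $L_2=V(F)\setminus L_1$. Then $|L_1|\le2m/\Delta\le\Delta$, so Lemma~\ref{lem:rounds} applies with $M=6\Delta=O(\sqrt m)$.

Theorem~\ref{thm:sparse}\eqref{it:degenerate} follows from Lemma~\ref{lem:degenerate} with $M=4d\chi$. Its final assertion holds because a $d$-degenerate graph has chromatic number at most $d+1\le2d$.
\end{proof}

\end{document}
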